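\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\be}{\bar\eta}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Quenched invariance principle for random walk driven by the exclusion process in dimensions $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random walk whose jump rates are arbitrary positive local functions of a symmetric simple exclusion process on $\Z^d$, $d\ge3$, satisfies a quenched central limit theorem. The rates need not be balanced, and there is no restriction on the drift, the particle density or the speed of the environment. The law of large numbers and the annealed central limit theorem hold even without ellipticity. The main tool is a square-summable bound on the bias that the initial configuration gives to the successive observations of the walk.
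\end{abstract}

\section{Introduction}
We study random walks in a time-dependent environment generated by a conservative particle system. Deuschel, Guo and Ram\'\i rez \cite{DGR}, building on Lawler \cite{L} and on Guo and Zeitouni \cite{GZ}, proved a quenched central limit theorem (QCLT) for balanced time-dependent environments and applied it to such systems. A balanced walk is a martingale, so the slow relaxation of the particle density cannot produce a drift. Without balance this slow relaxation is the central difficulty, and it obstructs even the law of large numbers.

Here we remove the balance assumption for the symmetric exclusion process in every dimension $d\ge3$. We do not replace it by any symmetry, ballisticity or smallness condition.

\subsection{RWRE driven by the exclusion process}
Let $\mathcal C$ be a finite set of {\it colours}, let $\pi$ be a probability vector on $\mathcal C$ with positive entries, and put $\nu:=\pi^{\otimes\Z^d}$. Fix $\gamma>0$. Initially each site of $\Z^d$ holds one {\it label}. The label that starts at $y$ has the colour $\eta_0(y)$ forever. Every nearest-neighbor edge rings at rate $\gamma$, and at each ring the labels at its two ends are exchanged. We write $\eta_t(x)$ for the colour at $x$ at time $t$. The measure $\nu$ is invariant for $(\eta_t)$. When $\mathcal C=\{0,1\}$, this is the {\it symmetric simple exclusion process} with density $\pi(1)$.

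Let $U\subset\Z^d\setminus\{0\}$ be finite. For $e\in U$ let $u(e,\eta)\ge0$ be a function of the colours in a finite box $\Lambda$. With $(\theta_x\eta)(y):=\eta(x+y)$, define the environment
\[
\omega_t(x,e):=u(e,\theta_x\eta_t).
\]
Under the {\it quenched law} $P^\omega$, the walk $(X_t)_{t\ge0}$ starts at $0$ and jumps from $x$ to $x+e$ at rate $\omega_t(x,e)$. Let $P_\eta$ be the joint law of environment and walk when $\eta_0=\eta$. The {\it annealed law} is $P_\nu:=\int P_\eta\,d\nu$. We call the environment {\it elliptic} if the vectors $e\in U$ with $\min_\eta u(e,\eta)>0$ span $\R^d$.

\begin{theorem}\label{annealed}
Let $d\ge3$, and let $\pi,\gamma,u$ be arbitrary. There are a vector $v\in\R^d$ and a covariance matrix $\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] $X_t/t\to v$ $P_\nu$-a.s., and $|E_\nu X_t-vt|\le Ct^{2/5}$ for $t\ge1$.
\item[(ii)] Under $P_\nu$, the process $X^{(n)}:=\big((X_{nt}-vnt)/\sqrt n\big)_{t\ge0}$ converges in law on $D([0,\infty);\R^d)$, as $n\to\infty$, to a Brownian motion with covariance $\Sigma$.
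\end{itemize}
\end{theorem}

\begin{theorem}\label{quenched}
Suppose in addition that the environment is elliptic.
\begin{itemize}
\item[(i)] The matrix $\Sigma$ is non-degenerate.
\item[(ii)] The QCLT holds: for $P_\nu$-almost every $\omega$, the convergence in Theorem~\ref{annealed}(ii) takes place under $P^\omega$.
\end{itemize}
\end{theorem}

For balanced rates the QCLT follows from \cite{DGR}, and for rates given by conductances from \cite{ACDS}. The general theory of unbalanced walks asks for mixing that is uniform in the initial configuration (see \cite{AHR,DKL,RV}), which a conservation law rules out.

Work on unbalanced walks on the exclusion process has concentrated on $d=1$. Limit theorems were obtained there for strong drift \cite{ASV} and for very fast or very slow environments \cite{HS}. Hil\'ario, Kious and Teixeira \cite{HKT} proved a law of large numbers outside at most two densities, and an annealed CLT when the speed is non-zero. See \cite{CKR,CP} for later developments. The non-perturbative arguments in $d=1$ use the ordering of trajectories.

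In higher dimensions more is known for a Poisson field of independent particles. After the perturbative results of \cite{HKS,BHSST}, Bethuelsen and V\"ollering \cite{BV} treated all densities. They obtained the law of large numbers for $d\ge5$ and the annealed CLT for $d\ge9$. That paper is the closest to ours in its aims. For the exclusion process with general rates, we know of no earlier law of large numbers or CLT in any dimension $d\ge2$.

\begin{rmk}
The role of the dimension can be seen heuristically. At time $t$ the initial configuration still biases the local density by about $t^{-d/4}$, and this is square-integrable at infinity exactly when $d\ge3$. Our theorems include the case $v=0$, where the walk does not outrun these fluctuations. In $d=1$, simulations suggest anomalous behaviour \cite{AT}. We make no claim for $d\le2$.
\end{rmk}

\begin{rmk}
Unlike \cite{DGR}, we do not construct an absolutely continuous invariant measure for the environment seen from the walk. We borrow several ideas from elsewhere. Approximate regeneration after a period in which the walk ignores the environment is due to Comets and Zeitouni \cite{CZ}. Square-summability of biases is the mechanism in the uniqueness theorem of Johansson and \"Oberg \cite{JO} for $g$-measures. The dyadic martingale decomposition is in the spirit of \cite{MW,PU}, and the passage from two walks to a QCLT is that of Bolthausen and Sznitman \cite{BS}.
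\end{rmk}

\subsection{An application of the QCLT}
The colours may themselves be vectors of jump rates, with $u(e,\eta):=\eta(0)(e)$. Then $\gamma=0$ would give the usual random walk in an iid static environment.

\begin{corollary}
Let $d\ge3$. Take an iid nearest-neighbor environment on $\Z^d$ whose rates have finitely many values, all positive. Exchange the environments of neighboring sites at any rate $\gamma>0$. Then the walk has a deterministic velocity and satisfies the QCLT with a non-degenerate covariance matrix.
\end{corollary}

\subsection{Organization of the article}
Section~\ref{tools} presents two tools. The first says that the walk cannot seek out rare local patterns. The second says that the colours it meets are almost iid, even given the initial configuration. In Section~\ref{sec-annealed} we combine them to prove Theorem~\ref{annealed}. The proof of the second tool is deferred to Section~\ref{sec-colour}. Theorem~\ref{quenched} is proved in Section~\ref{sec-quenched}.

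\section{Two preliminary tools}\label{tools}
After a linear change of time we may assume $\sum_eu(e,\eta)\le1$. We give the walk a Poisson {\it clock} of rate one. At each ring the walk inspects the sites of $X_{t-}+\Lambda$ in a fixed order, and then uses an independent {\it coin} to choose its jump, which may be zero. Let $\F_t$ be generated by $\eta_0$ and by all rings and coins up to time $t$. The environmental process $\be_t:=\theta_{X_t}\eta_t$ is Markov.

Constants $C,c>0$ may depend on $d,\pi,\gamma,u$. Put $\Lambda_r:=[-r,r]^d\cap\Z^d$. The transition kernel of one label satisfies $p_t(x,y)\le C(1+t)^{-3/2}$. A quantity is {\it negligible} in $n$ if it is $O(n^{-k})$ for every $k$. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has negligible probability.

For $n\ge Ct$, the probability that the walk or a given label makes more than $n$ jumps in time $t$ is at most $e^{-n}$. We refer to this as {\it finite speed}. Since $\theta_x\eta_t$ has law $\nu$ under $P_\nu$, it gives
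\begin{equation}\label{transfer}
P_\nu(\be_t\in B)\le\sum_x\min\{\nu(B),P_\nu(X_t=x)\}\le C(1+t)^d\nu(B)^{1/2}.
\end{equation}

\subsection{Rare events along the walk}
We need Liggett's correlation inequality \cite[Ch.~VIII]{Li} in a time-dependent form. In a {\it stirring process with obstacles}, labels occupy a deterministic set $D_t\subset\Z^d$ with finite complement, and edges with both ends in $D_t$ ring at rate $\gamma$. The set $D_t$ changes at finitely many times. At each such time the labels are moved by a deterministic injection $D_{t-}\to D_t$, and new labels are put on the sites that it misses. Let $k(s,x;t,y)$ be the transition kernel of one label.

\begin{lemma}\label{nc}
Let $f\ge0$ be bounded and set $\phi_s(x):=\sum_yk(s,x;t,y)f(y)$. If $Y^1,\dots,Y^n$ are the trajectories of distinct labels, then $\prod_j\phi_s(Y^j_s)$, $s\le t$, is a supermartingale.
\end{lemma}
\begin{proof}
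For independent walks the product would be a martingale. The two generators differ only on edges $\{x,y\}$ occupied by two of the labels. On such an edge an exchange leaves the product unchanged. Independent jumps would contribute $\gamma(\phi_s(x)-\phi_s(y))^2$ times the other factors, which is non-negative.
\end{proof}

A family of events $B_n\subset\mathcal C^{\Z^d}$, indexed by a set of positive integers, is called {\it rare} if $\nu(B_n)$ is negligible and $B_n$ depends only on the colours in $\Lambda_{n^a}$, for some fixed integer $a\ge1$. Put $G_L:=\bigcap_{n\ge L}B_n^c$.

\begin{theorem}\label{rare}
For every rare family there are a constant $C$ and functions $\rho_t\ge0$, with $\int\rho_t\,d\nu$ negligible in $t$, such that
\[
P_\eta(\be_t\notin G_L)\le C/L+\rho_t(\eta)\qquad\text{for all }\eta,\ t\ge1,\ L\ge C.
\]
\end{theorem}
\begin{proof}
{\it Step 1.} Let $r$ be a large integer, let $B$ depend on $\Lambda_r$, and put $s:=r^{2d}$. We claim that
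\begin{equation}\label{hyper}
\norm{P_\cdot(\eta_s\in B)}_{L^r(\nu)}\le2\nu(B).
\end{equation}
The $r$-th power of the left side is the probability that $r$ independent stirrings of one $\nu$-distributed configuration all lie in $B$ at time $s$. In the $j$-th stirring, let $O_j$ be the set of starting points of the labels that end in $\Lambda_r$. Put $n_j:=|O_j\cap\bigcup_{i<j}O_i|$. Given all the stirrings and the colours on $\bigcup_{i<j}O_i$, the $j$-th configuration is in $B$ with probability at most $(\min\pi)^{-n_j}\nu(B)$. Lemma~\ref{nc}, applied backwards in time, gives
\[
E\big[(\min\pi)^{-n_j}\,\big|\,O_1,\dots,O_{j-1}\big]\le\exp(Cr^{2d+1}s^{-3/2})\le2.
\]
This proves \eqref{hyper}.

{\it Step 2.} Suppose also that $\nu(B)\le r^{-M}$, where $M:=4d^2+3$. Let $g_x(\eta)$ be the $P_\eta$-probability that $\theta_x\eta_s\in B$ and that all labels in $x+\Lambda_r$ at time $s$ started in $\Lambda_{s^3}$. The event
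\[
B^+:=\Big\{\sum_{x\in\Lambda_{s^2}}g_x>r^{-2}\Big\}
\]
depends on $\Lambda_{r^+}$, with $r^+:=s^3$. By \eqref{hyper} and Markov's inequality, $\nu(B^+)\le2^{-r}\le(r^+)^{-M}$. By finite speed, $P_\eta(\be_s\in B)\le2r^{-2}$ for $\eta\notin B^+$. Hence, for all $\eta$ and $t\ge s$,
\[
P_\eta(\be_t\in B)\le2r^{-2}+P_\eta(\be_{t-s}\in B^+).
\]

{\it Step 3.} For large $n$, iterate this inequality, starting with $B=B_n$ and $r=n^a$, until the remaining time is smaller than the next value of $s$. We get
\[
P_\eta(\be_t\in B_n)\le4n^{-2}+P_\eta(\be_{t_n}\in B_n')
\]
for some $t_n\le t$. The event $B_n'$ belongs to a scale $r_n\ge\max\{n,(t/2)^{1/2d}\}$, and $\nu(B'_n)\le C_kr_n^{-k}$ for every $k$. Let $\rho_t(\eta)$ be the sum of the last terms over all large $n$. By \eqref{transfer}, its integral is negligible.
\end{proof}

\begin{rmk}\label{localize}
Suppose that a function $g_n(\eta)$ changes by at most a negligible amount $e_n$ when $\eta$ is altered outside $\Lambda_{n^a}$, and that $\nu(g_n>a_n)$ is negligible. Then there is a rare family such that $g_n\le a_n+e_n$ outside $B_n$. Indeed, let $B_n$ consist of the configurations that agree on $\Lambda_{n^a}$ with some $\eta'$ satisfying $g_n(\eta')>a_n+e_n$.
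\end{rmk}

\subsection{An estimate on the colours met by the walk}\label{sub-colour}
From now on $L$ and $T$ denote powers of two. Let $P^L_\eta$ and $P^L_\nu$ be the laws conditioned on the clock of the walk not ringing in $[0,L]$.

A label is {\it discovered} when the walk inspects it for the first time. Say that the $i$-th label to be discovered is found at time $t_i$ at the site $x_i$, has colour $\xi_i$, and started at $o_i$. Let $S_t$ be the set of positions at time $t$ of the labels discovered so far.

It is convenient to use two independent families $N,N'$ of edge rings. At time $t$ an edge obeys $N$ if it touches $S_{t-}$, and $N'$ otherwise. This choice is predictable, so the resulting rings have the correct law. Let $\cN$ denote $N$ together with the clock and the coins of the walk. The {\it forward data} $(\cN,(\xi_i))$ determine the walk, the points $(t_i,x_i)$ and the motion of each label after its discovery, in a non-anticipating way.

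Let $\cH_i$ be generated by $\cN$ and by the colours and entire trajectories of the first $i$ discovered labels. Note that $(t_i,x_i)$ is $\cH_{i-1}$-measurable. We use two facts.
\begin{itemize}
\item[(F1)] Under $P_\nu^L$, the $\xi_i$ are iid with law $\pi$ and independent of $(\cN,N')$. Given $\cH_{i-1}$, the initial colours outside $\{o_1,\dots,o_{i-1}\}$ are iid with law $\pi$.
\item[(F2)] Under every $P^L_\eta$, the conditional law $q_i$ of $o_i$ given $\cH_{i-1}$ is the law at time $0$ of the following backward walk from $(t_i,x_i)$. It crosses at rate $\gamma$ each edge that does not touch the first $i-1$ labels, and it is exchanged with any of these labels that moves onto it.
\end{itemize}
Fact (F1) holds because, for fixed $(\cN,N')$, the walk reads distinct coordinates of an iid field one after another. For (F2), note that tracing a label backwards examines $N'$ only on the edges touching its trajectory. By induction, the rings of $N'$ not yet examined still form a Poisson process.

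Thus, under $P^L_\eta$, the conditional law of $\xi_i$ given $\cH_{i-1}$ is
\[
\pi_i(a):=\sum_yq_i(y)1_{\eta(y)=a}.
\]
An index $i$ with $t_i\in[T,2T)$ is {\it good} if
\begin{equation}\label{good}
i\le3|\Lambda|T,\qquad q_i(\Lambda_{T^2}^c)\le T^{-1},\qquad
\max_{a\in\mathcal C}\Big|\sum_{y\in\Lambda_{T^2}}q_i(y)\big(1_{\eta_0(y)=a}-\pi(a)\big)\Big|\le T^{-2/3}.
\end{equation}
In that case $\max_a|\pi_i(a)-\pi(a)|\le2T^{-2/3}$. Let $i_*$ be the first index that is not good. The {\it failure time} is $\zeta:=t_{i_*}$, with $\zeta:=\infty$ if all indices are good.

\begin{theorem}\label{colour}
The probability $P^L_\nu(T\le\zeta<2T)$ is negligible in $T$, uniformly in $L\le T$.
\end{theorem}

Changing $\eta$ outside $\Lambda_{T^2}$ affects the event $\{T\le\zeta<2T\}$ only if a label from outside this box is discovered before time $2T$. So Theorem~\ref{colour}, Markov's inequality and Remark~\ref{localize} give a rare family $(B_T)$ and a negligible sequence $\varepsilon_T$ such that
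\begin{equation}\label{failure}
P^L_\eta(T\le\zeta<2T)\le\varepsilon_T\qquad\text{for all }L\le T\text{ and }\eta\in G_L.
\end{equation}
From now on $B_T$ and $G_L$ refer to this family.

\section{Proof of the annealed CLT (Theorem~\ref{annealed})}\label{sec-annealed}
Let $|x|_*$ be either the Euclidean norm or $|x\cdot\ell|$ for a unit vector $\ell$. The second choice is needed in Section~\ref{sec-quenched}. Define
\[
W_t(\eta):=\sup_f|E_\eta f(X_t)-E_\nu f(X_t)|,\qquad \sigma(t):=\sup_{s\le t}E_\nu|X_s-E_\nu X_s|_*,
\]
where $f$ ranges over the functions that are $1$-Lipschitz for $|\cdot|_*$. Both quantities are at most $Ct$. The main step is the following bound.

\begin{prop}\label{forget}
There is a function $V\ge1$ with $\nu$-moments of all orders such that, for all $\eta$ and $t$,
\[
W_t(\eta)\le CV(\eta)+C\sum_{T<t}T^{-1/7}\sigma(2T).
\]
\end{prop}

Fix $n$, and put $\overline W:=\sup_{t\le n}W_t$ and $w(T):=\sup_{s\le2T}\norm{\overline W(\be_s)}_{L^2(P_\nu)}$. When $T\le\zeta<2T$, write $\zeta^+:=2T$.

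\begin{lemma}\label{attempt}
There is $C_1$ such that for all large $L$, all $\eta\in G_L$, all $t\le n$ and all $1$-Lipschitz $f$,
\[
|E^L_\eta f(X_t)-E^L_\nu f(X_t)|\le D+E^L_\eta\big[1_{\zeta<\infty}\overline W(\be_{\zeta^+})\big],
\]
where $D:=C_1\sum_{L\le T<n}T^{-1/7}\big(1+\sigma(2T)+w(T)\big)$.
\end{lemma}
\begin{proof}
Work under $P:=P^L_\eta$. In the forward data, replace $\xi_i$ by a fresh $\pi$-distributed colour whenever $i\ge i_*$ or $t_i>t$. Let $\tilde X$ be the walk determined by the modified data. Set
\[
Z_s:=\prod_{i<i_*,\ t_i\le s}\frac{\pi_i(\xi_i)}{\pi(\xi_i)},\qquad Q:=Z_t^{-1}P.
\]
For large $L$, the vectors $\pi_i$ with $i<i_*$ have positive entries. The event $\{i<i_*\}$ is $\cH_{i-1}$-measurable. By (F2), under $Q$ the modified colours are iid with law $\pi$ and independent of $\cN$, whose law is unchanged. By (F1), the modified data therefore have the law that the forward data have under $P^L_\nu$.

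For $L\le T<t$ put $T':=\min\{2T,t\}$. At most $CT$ factors of $Z$ belong to $[T,2T)$. Each is $1+O(T^{-2/3})$ and has conditional $Q$-mean one. Thus $E_QZ_s^p\le\exp(C_p\sum_TT^{-1/3})$, and Burkholder's inequality gives
\begin{equation}\label{Z}
\norm{Z_{T'}-Z_T}_{L^p(Q)}\le C_pT^{-1/6},\qquad p\ge2.
\end{equation}

Let $m_T$ be the $Q$-expectation of $f(\tilde X_t)$ given the modified data up to time $T'$, the values $Z_s$ for $s\le T'$, and $\min\{\zeta,T'\}$. Under $Q$, the later part of $\cN$ and the later colours are independent of these variables. So $m_T$ is the same function of the data as the corresponding conditional expectation under $P^L_\nu$. The function $f_T(z):=E_\nu f(z+X_{t-T'})$ is $1$-Lipschitz. By the Markov property and Jensen's inequality,
\begin{equation}\label{mT}
\norm{m_T-f_T(\tilde X_{T'})}_{L^2(Q)}\le w(T).
\end{equation}
Here we used that, after time $L$, the law $P^L_\nu$ is a time shift of $P_\nu$.

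Since $Z_L=1$, for any constants $c_T$ we have
\[
E_Pf(\tilde X_t)-E^L_\nu f(X_t)=\sum_{L\le T<t}E_Q\big[(Z_{T'}-Z_T)(m_T-c_T)\big].
\]
Take $c_T:=f_T(E_Q\tilde X_{T'})$, and let $p'$ be conjugate to $p=84$. Interpolation between $L^1$ and $L^2$ gives $\norm{f_T(\tilde X_{T'})-c_T}_{L^{p'}(Q)}\le C(1+\sigma(2T))T^{1/42}$. By H\"older's inequality, \eqref{Z} and \eqref{mT}, the sum is at most $D/2$ in absolute value if $C_1$ is large.

It remains to compare $\tilde X_t$ with $X_t$. They agree outside the events $A_T:=\{T\le\zeta<T'\}$. On $A_T$ we have $Z_t=Z_{T'}$, so \eqref{mT} and \eqref{failure} give
\[
\big|E_P1_{A_T}\big(f(\tilde X_t)-f_T(\tilde X_{T'})\big)\big|\le w(T)\big(E_P1_{A_T}Z_t\big)^{1/2}\le Cw(T)\varepsilon_T^{1/4}.
\]
Next, $E_P1_{A_T}|f_T(\tilde X_{T'})-f_T(X_{T'})|\le CT\varepsilon_T^{1/2}$. Finally, the Markov property gives
\[
\big|E_P1_{A_T}\big(f_T(X_{T'})-f(X_t)\big)\big|\le E_P1_{A_T}W_{t-T'}(\be_{T'}),
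\]
and the right side vanishes unless $T'=2T$. Summing over $T$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{forget}]
Let $L$ be large. Call a multiple $s$ of $L$ {\it admissible} if $\be_s\in G_L$ and the clock does not ring in $(s,s+L]$. At the first admissible time $\tau$ we start an {\it attempt}. This means that we run the construction of Section~\ref{sub-colour} afresh from the configuration $\be_\tau$. If the attempt has a finite failure time, we repeat the procedure from time $\tau+\zeta^+$. By \eqref{failure}, each attempt fails with conditional probability at most $1/2$. Let $\tau_\infty$ be the starting time of the attempt that never fails, and set $V(\eta):=E_\eta[\tau_\infty+L]$.

We first show that $P_\nu(\tau_\infty>r)$ is negligible in $r$. Let $K$ be a multiple of $L$ of order $r^{1/4}$. By \eqref{transfer}, w.o.p.\ $\rho_{K-L}(\be_{jK})\le1/4$ whenever $jK\le r$. When this bound holds, Theorem~\ref{rare} shows that $(j+1)K-L$ is admissible with conditional probability at least $e^{-L}/2$. Hence w.o.p.\ every subinterval of $[0,r]$ of length $2K^2$ contains an admissible time. Also, w.o.p.\ there are at most $K$ attempts, and by \eqref{failure} each failed one has $\zeta^+\le K$. Then $\tau_\infty\le CK^3\le r$. In particular $V$ has all moments.

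Given $\tau$ and the history up to $\tau$, the future has law $P^L_{\be_\tau}$. Omitting the displacement up to time $\tau$, and replacing $E^L_\nu f(X_{(t-\tau)_+})$ by $E_\nu f(X_t)$, costs at most $CE_\eta[\tau+L]$. So Lemma~\ref{attempt} gives
\[
\overline W(\eta)\le CE_\eta[\tau+L]+D+E_\eta\big[1_{\zeta<\infty}\overline W(\be_{\tau+\zeta^+})\big].
\]
As $\overline W$ is bounded, iteration yields $\overline W\le CV+2D$. Then \eqref{transfer} and the moments of $V$ give $w(T)\le C_LT^{1/14}+2D$. Consequently
\[
D\le C_L+C_1\sum_{T<n}T^{-1/7}\sigma(2T)+CC_1L^{-1/7}D.
\]
We now fix $L$ so that the last coefficient is at most $1/2$, and take $n=t$.
\end{proof}

For random variables depending on a parameter $h\ge2$, write $Y\prec g$ if $\norm Y_{L^p(P_\nu)}\le C_{p,\kappa}h^\kappa g$ for all $p\ge1$ and $\kappa>0$. This implies that $|Y|\le h^\kappa g$ w.o.p.\ for every $\kappa>0$. The relation is preserved by conditional expectations and by maxima over $h^C$ variables. By \eqref{transfer}, $F(\eta_0)\prec g$ implies $F(\be_t)\prec g$ for $t\le h^C$.

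For $b=h2^{-k}\ge1$ define the martingale sum
\[
M_b:=\sum_{0\le j<h/b}\big(X_{(j+1)b}-E[X_{(j+1)b}|\F_{jb}]\big).
\]

\begin{lemma}\label{moments}
There are $v$ and $\Sigma$ such that $Y_t:=X_t-vt$ satisfies $|E_\nu Y_h|\le Ch^{2/5}$ and
\begin{gather}
\sup_{t\le h}|Y_t|\prec h^{1/2},\qquad Y_h-M_b\prec h^{1/2}b^{-1/10},\label{mom1}\\
E_\eta Y_h\prec h^{2/5},\qquad E_\eta[Y_hY_h^{\top}]-h\Sigma\prec h^{0.91}.\label{mom2}
\end{gather}
\end{lemma}
\begin{proof}
Use the Euclidean norm, and let $\chi:=\limsup_{t\to\infty}\log(1+\sigma(t))/\log t\le1$. For any $\beta>(\chi-1/7)_+$, Proposition~\ref{forget} gives $W_t\le C(V+t^\beta)$. The difference $M_{2b}-M_b$ is the sum over $j<h/2b$ of the martingale differences
\[
E[X_{(2j+2)b}-X_{(2j+1)b}|\F_{(2j+1)b}]-E[X_{(2j+2)b}-X_{(2j+1)b}|\F_{2jb}].
\]
Each of them is $\prec b^\beta$, as one sees by subtracting $E_\nu X_b$ from both terms. So $M_{2b}-M_b\prec(h/b)^{1/2}b^\beta$. Also $X_h-M_h-E_\nu X_h\prec h^\beta$. Summing over scales,
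\begin{equation}\label{dyadic}
X_h-E_\nu X_h-M_b\prec h^{1/2}b^{\beta-1/2}+h^\beta.
\end{equation}
For $b\in[1,2)$ we have $M_b\prec h^{1/2}$. Therefore $\chi\le\max\{1/2,\chi-1/7\}$, which forces $\chi\le1/2$. We may thus take $\beta=2/5$.

We use the following elementary fact. Suppose $g$ is locally bounded and $|g(s+t)-g(s)-g(t)|\le C(1+s+t)^a$ with $a<1$. Then $\lim_k2^{-k}g(2^kt)$ exists, is linear in $t$, and differs from $g(t)$ by $O((1+t)^a)$. By the Markov property this applies to $g(t)=E_\nu X_t$ with $a=2/5$. It defines $v$, and gives \eqref{mom1} and the first part of \eqref{mom2}.

Let $\Gamma_t:=E_\nu[Y_tY_t^\top]$. Truncate $yy^\top$ at $|y|=h^{1/2+\kappa}$. The truncated function has Lipschitz constant $Ch^{1/2+\kappa}$, and the truncation error is negligible by \eqref{mom1}. Hence $E_\eta[Y_tY_t^\top]-\Gamma_t\prec h^{9/10}$ for $t\le h$. The Markov property now gives $|\Gamma_{s+t}-\Gamma_s-\Gamma_t|\le C(1+s+t)^{0.91}$. The elementary fact defines $\Sigma$ and completes the proof.
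\end{proof}

The last ingredient is a crude quantitative form of Lindeberg's method.

\begin{lemma}\label{lindeberg}
Let $J_1,\dots,J_m$ be random vectors adapted to a filtration $(\mathcal G_j)$. Suppose that, for a covariance matrix $\Gamma$ and all $j$,
\[
E\big|E[J_j|\mathcal G_{j-1}]\big|\le\frac1m,\qquad E\big|E[J_jJ_j^\top|\mathcal G_{j-1}]-\Gamma\big|\le\frac1m,\qquad E|J_j|^4\le m^{1/100}.
\]
Let $I_s:=m^{-1/2}\sum_{j\le ms}J_j$ for $s\in[0,1]$, and let $\mathbf B$ be a Brownian motion with covariance $\Gamma$. If $F$ is measurable, bounded by $1$ and $1$-Lipschitz in the uniform norm, then $|EF(I)-EF(\mathbf B)|\le C_\Gamma m^{-1/100}$.
\end{lemma}
\begin{proof}
Let $k:=\lceil m^{1/20}\rceil$, and replace each path by the step function given by its values at $k$ equally spaced times. By the inequalities of Doob and Burkholder in $L^4$, this costs at most $Cm^{-1/2}+C(m^{1/100}/k)^{1/4}\le Cm^{-1/100}$. Mollify the resulting function of $k$ vectors at scale $1/k$, at a cost of $C/k$. Its derivatives of order at most three with respect to any one increment are then at most $Ck^6$.

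Now replace $J_m,J_{m-1},\dots,J_1$, in this order, by independent Gaussian vectors with covariance $\Gamma$. By Taylor's formula the total error is at most $Ck^6m^{1/100-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{annealed}]
Part (i) follows from Lemma~\ref{moments} and the Borel--Cantelli lemma. For (ii), put $m:=\lceil n^{1/400}\rceil$, $g:=n/m$ and $J_j:=(Y_{jg}-Y_{(j-1)g})/\sqrt g$. By \eqref{mom1} and \eqref{mom2}, Lemma~\ref{lindeberg} applies for large $n$, and $\sup_{s\le1}|X^{(n)}_s-I_s|\prec m^{-1/2}$. Hence, with $\mathbf B$ of covariance $\Sigma$,
\begin{equation}\label{one-walk}
|E_\nu F(X^{(n)})-EF(\mathbf B)|\le Cn^{-c}.
\end{equation}
This gives convergence on $[0,1]$, and by scaling on every bounded interval.
\end{proof}

\section{Proof of the colour estimate (Theorem~\ref{colour})}\label{sec-colour}
We must show that the starting point of a newly discovered label is spread out, even given the trajectories of all the earlier ones. We treat first the parts of those trajectories after discovery, which are adapted forwards in time. We then treat the parts before discovery, which are adapted backwards in time once the forward data are fixed.

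Throughout this section we work under $P^L_\nu$, and ``negligible'' refers to $T$. We start with two bounds for a stirring process with obstacles. For an edge $e$, let $k(s,x;t,e)$ be the sum of the kernel over the two ends of $e$. Lemma~\ref{nc} with $f=1_e$ shows that labels at $x\ne y$ at time $s$ satisfy
\begin{equation}\label{pair}
P(\text{they are adjacent at time }t)\le\sum_ek(s,x;t,e)\,k(s,y;t,e).
\end{equation}

\begin{lemma}\label{sparse}
Consider a stirring process with obstacles on a time interval of length at most $3T$, with $k(s,x;t,y)\le\bar k(t-s):=A(1+t-s)^{-3/2}$ for some $A\ge1$. At certain deterministic times, at most $\log^2T$ in any unit interval, we mark up to $|\Lambda|$ labels in an adapted way. Assume that the obstacles, the sites moved by the injections and the sites of marking lie in $\Lambda_{T^2/2}$. Let $R_s$ be the set of positions of the marked labels. Then for each $s\le t$, w.o.p.\ (uniformly in these data),
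\begin{equation}\label{density}
\sup_x\sum_{y\in R_s}k(s,y;t,x)\le CA(1+t-s)^{-1/2}\log^2T.
\end{equation}
\end{lemma}
\begin{proof}
Fix $x$, call the sum $H$, and put $\lambda:=1/\bar k(t-s)$. By Lemma~\ref{nc}, the process $\prod_{y\in R_r}(1+\lambda k(r,y;t,x))$, $r\le s$, is a supermartingale between markings. A label marked at time $r$ multiplies it by at most $e^{\lambda\bar k(t-r)}$. Since $1+z\ge e^{z/2}$ on $[0,1]$,
\[
Ee^{\lambda H/2}\le\exp\big(C\lambda A(1+t-s)^{-1/2}\log^2T\big).
\]
So the bound fails at $x$ with probability at most $e^{-\log^2T}$, and we sum this over $x\in\Lambda_{T^2}$. The sum of $H$ over all other $x$ has the same mean as the number of marked labels from $R_s$ that lie outside $\Lambda_{T^2}$ at time $t$. This is negligible by finite speed.
\end{proof}

\noindent{\it Step 1: conditioning on the forward data.} Let $k(s,y;t,x)$ be the probability, given the forward data, that the label at $y$ at time $s$ is at $x$ at time $t$ and is still undiscovered. By (F1), $N'$ is independent of the forward data. So these kernels satisfy the Chapman--Kolmogorov equation, and their row and column sums are at most one. We claim that w.o.p.
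\begin{equation}\label{kernel}
\sup_{x,y}k(s,y;t,x)\le A(1+t-s)^{-3/2}\quad\text{for all }0\le s\le t\le2T,\qquad A:=T^{1/200}.
\end{equation}

Put $K:=\lceil A^{1/8d}\rceil$ and let $c_1$ be a small constant. Call a time $z$ {\it quiet} if the clock of the walk does not ring in $(z,z+1]$ and its rings $r\le z$ satisfy $\sum_r(1+z-r)^{-3/2}\le c_1$. W.o.p., within $[0,3T]$, every unit interval contains at most $\log^2T$ rings and every interval of length $K$ contains some $[z,z+1]$ with $z$ quiet.

To check the second property, note that rings before $z-\sqrt K$ contribute at most $CK^{-1/4}\log^2T$ to the sum. The rings in $[z-\sqrt K,z+1]$ meet the requirement, with $c_1/2$ in place of $c_1$, with probability bounded below. These events are independent for $c\sqrt K$ well-separated choices of $z$. Both properties persist when the rings in $[0,L]$ are deleted. We fix a clock that has them.

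Fix $(s,y)$ and an integer $m$. Use the same forward data and $m$ independent copies of $N'$ to obtain $m$ stirring processes. Let $Y^j$ be the trajectory of the label at $(s,y)$ in the $j$-th process, and call it {\it alive} until it enters $S$. Then
\begin{equation}\label{replica}
E\sum_xk(s,y;t,x)^m=P(Y^1,\dots,Y^m\text{ are alive and at one site at time }t).
\end{equation}
In the joint filtration each $Y^j$ is a simple random walk. Two living copies at different sites never jump simultaneously. Indeed, an edge incident to both does not touch $S$, so on that edge they obey different copies of $N'$.

A {\it meeting} of two copies is a maximal interval on which both are alive and at the same site. Between meetings their difference is a simple random walk. By transience, w.o.p.\ there are at most $K$ meetings.

We next bound the length of a meeting. Apply Lemma~\ref{sparse} without obstacles, marking the discovered labels. It shows that w.o.p.
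\[
\sup_x\sum_{y'\in S_r}p_K(y',x)\le c_1\qquad\text{for all multiples $r\le2T$ of $2K$}.
\]
Suppose that this bound holds at $r$ and that $Y^1,Y^2$ are meeting at time $r$. Choose a quiet $z$ with $[z,z+1]\subset[r+K,r+2K]$. Apply \eqref{pair} from time $r$ to the labels in $S_r$, and from the time of discovery to the later ones. For $t\in[z,z+1]$ and $c_1$ small, we get
\[
P(Y^1_t\text{ is alive and has a neighbor in }S_t\mid\text{the past at }r)\le Cc_1\le\tfrac12.
\]
When there is no such neighbor, a meeting ends at rate at least $\gamma$. So the conditional probability $a$ that the meeting lasts until $z+1$ satisfies $1-a\ge\gamma(a-1/2)$. Thus $a\le1-c$, and w.o.p.\ no meeting in $[0,2T]$ is longer than $3K^2$.

Let $\hat Y^j$ have the increments of $Y^j$ while $Y^j$ is alive and in no meeting, and independent simple random walk increments otherwise. The $\hat Y^j$ have constant jump rates and no common jumps, so they are independent simple random walks. W.o.p.\ the meetings last at most $C_mK^3$ in total, and then w.o.p.\ $|Y^j-\hat Y^j|\le K^4$ as long as $Y^j$ is alive. Hence \eqref{replica} is at most
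\[
\big(CK^{4d}(1+t-s)^{-3/2}\big)^{m-1}
\]
plus a negligible term.

Since $K^{4d}\le CA^{1/2}$ and $m$ is arbitrary, Markov's inequality gives \eqref{kernel} w.o.p., with $A/10$ in place of $A$, for all integers $s,t$ and all $y\in\Lambda_{T^2}$. W.o.p.\ the sets $S_t$, $t\le2T$, lie in $\Lambda_{T^2/2}$, and then $k\le p+Ce^{-T}$ for the remaining $y$. The Chapman--Kolmogorov equation extends the bound to real times. This proves \eqref{kernel}.

\medskip
\noindent{\it Step 2: conditioning on the earlier parts of the trajectories.} Fix forward data for which \eqref{kernel} and the above bounds on the clock and on $S$ hold. Fix $i$ with $t_i\in[T,2T)$. We show that w.o.p.
\begin{equation}\label{l2}
\norm{q_i}_2^2:=\sum_yq_i(y)^2\le T^{-7/5}.
\end{equation}

Run time backwards from $t_i$. In this step $s,t\in[0,t_i]$ denote reversed times. The undiscovered labels form a stirring process with obstacles, driven by $N'$. Its kernel is the transpose of the one in Step 1. We again call it $k$, so that $k\le\bar k$ with $A=T^{1/200}$. Each label $j<i$ enters this process at a deterministic time and site, and we mark it there. Let $R_s$ be the set of marked positions, and let $\cR_s$ be generated by the marked trajectories up to reversed time $s$.

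Let $\mu_s$ be the law of the position of label $i$ at time $s$ given $\cR_s$. It evolves by the rule in (F2), so $\mu_{t_i}=q_i$. The kernels of this evolution have row and column sums at most one. In particular $\norm{\mu_s}_2$ is non-increasing.

Now put $K:=A^5$. Suppose that \eqref{density} holds for the pair of times $(s-K,s)$. We claim that, given $\cR_{s-K}$, the label at any unmarked site $y$ at time $s-K$ is adjacent to $R_s$ at time $s$ with probability at most
\[
\vartheta:=CAK^{-1/2}\log^2T.
\]
For the labels already marked at time $s-K$, this follows from \eqref{pair} and \eqref{density}. Consider a label marked later, at a deterministic point $(r,x)$. By \eqref{pair} and the Chapman--Kolmogorov equation, it contributes at most
\[
\sum_ek(s-K,y;s,e)\,k(r,x;s,e)\le4d\,\bar k(K).
\]
There are at most $CK\log^2T$ such labels, so the claim follows.

By Jensen's inequality, $\mu_s^2$ is at most the image of $\mu_{s-K}^2$ under the evolution kernel. On the event \eqref{density} we therefore have
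\begin{equation}\label{adjacent}
E\Big[\sum_{x\text{ adjacent to }R_s}\mu_s(x)^2\,\Big|\,\cR_{s-K}\Big]\le\vartheta\norm{\mu_{s-K}}_2^2.
\end{equation}

For fixed $t$, the process $s\mapsto\sum_x\mu_s(x)k(s,x;t,\cdot)$ is the conditional law of the position at time $t$ given $\cR_s$. It is thus an $\ell^2$-valued martingale, and it has finite variation. It jumps only when a marked label at some $y$ is exchanged with an unmarked label at some $x$. That jump equals $\mu_{s-}(x)\big(k(s,y;t,\cdot)-k(s,x;t,\cdot)\big)$, and its squared norm is at most $2\mu_{s-}(x)^2\bar k(t-s)$.

Fix $s_0$ and put $\varphi(t):=E[\norm{\mu_{s_0+t}}_2^2|\cR_{s_0}]$. The martingale isometry and \eqref{adjacent} give, for $t>2K$,
\[
\varphi(t)\le\bar k(t)+C\int_0^K\bar k(t-s)\,ds+C\vartheta\int_K^t\bar k(t-s)\varphi(s-K)\,ds+\mathcal E.
\]
Here $\mathcal E$ is $CA$ times the integral over all $s$ of the conditional probability that \eqref{density} fails for $(s-K,s)$. Its mean is negligible, so $\mathcal E\le T^{-2}$ w.o.p.

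On this event let $\Phi:=\sup_t(K+t)^{3/2}\varphi(t)$, which is finite because $\varphi\le1$ and $t\le2T$. Using $\varphi\le1$ for $t\le2K$, we obtain
\[
\Phi\le CK^{3/2}+CAK+C\vartheta A\,\Phi.
\]
As $\vartheta A\le CA^{-1/2}\log^2T\to0$, it follows that $\varphi(t)\le CA^8t^{-3/2}$.

Split $[0,t_i]$ into $\lceil A\rceil$ equal intervals and apply this bound to each. Given the past at the start of an interval, the mean of $\norm\mu_2^2$ at its end is w.o.p.\ at most $CA^{10}T^{-3/2}\le T^{-7/5}/2$. So in each interval $\norm\mu_2^2$ falls below $T^{-7/5}$ with conditional probability at least $1/2$. It never increases, and \eqref{l2} follows.

\medskip
\noindent{\it Step 3: conclusion.} W.o.p.\ the clock rings at most $3T$ times before time $2T$. This gives the first condition in \eqref{good}. The second holds w.o.p.\ by finite speed and Markov's inequality. The measure $q_i$ is $\cH_{i-1}$-measurable and vanishes on $\{o_1,\dots,o_{i-1}\}$. By (F1) and Hoeffding's inequality, on the event \eqref{l2} the third condition fails with conditional probability at most $C\exp(-2T^{1/15})$. A union bound over $i\le3|\Lambda|T$ proves Theorem~\ref{colour}.\qed

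\section{Proof of the QCLT (Theorem~\ref{quenched})}\label{sec-quenched}
\subsection{Non-degeneracy}
Suppose that $\ell\cdot\Sigma\ell=0$ for a unit vector $\ell$. Define $W_t$, $\sigma$ and the growth exponent $\chi$ of $1+\sigma$ using $|x|_*=|x\cdot\ell|$. By \eqref{mom2}, $\chi<1/2$.

\medskip\noindent{\it Step 1.} We show that $\chi=0$. Otherwise put $\beta:=\min\{\chi,1/7\}>0$ and let $\kappa$ be small. Choose arbitrarily large $t$ with $E_\nu|X_t-E_\nu X_t|_*\ge t^{\chi-\kappa}$, and set $m:=\lceil t^\beta\rceil$.

Replace the $m$ increments of length $t$ in $X_{mt}$ by independent copies of $X_t$, starting with the last. By Proposition~\ref{forget}, this changes the mean of any $1$-Lipschitz function by at most $Cmt^{\chi-\beta+\kappa}$. The Marcinkiewicz--Zygmund inequality then gives
\[
\sigma(mt)\ge c\sqrt m\,t^{\chi-\kappa}-Ct^{\chi+\kappa}.
\]
Hence $\chi(1+\beta)\ge\chi+\beta/2$, which contradicts $\chi<1/2$. So $\chi=0$, and Proposition~\ref{forget} becomes
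\begin{equation}\label{bounded}
W_t\le CV\qquad\text{for all }t.
\end{equation}

\noindent{\it Step 2.} We control $V$ along the walk. Let $V_r$ be the conditional $\nu$-expectation of $\min\{V,r\}$ given the colours in $\Lambda_{r^3}$. We claim that $\int|V-V_r|\,d\nu$ is negligible in $r$.

Resample the colours outside $\Lambda_{r^3}$, and keep all rings and coins. W.o.p., for both configurations, $\tau_\infty\le r$ and $\be_s\notin B_T$ for all integers $s\le r$ and all $T>r$. Also, w.o.p.\ no label from outside $\Lambda_{r^3}$ enters $\Lambda_{2r^2}$ before time $3r$, and the walks stay in $\Lambda_{r^2/2}$ until then. On these events the two procedures have the same admissible times up to $r$ and the same failures at scales $T\le r$. So they have the same $\tau_\infty$, and the claim follows.

The events $\{\max_{|x|\le r^2}|V_{r+1}-V_r|(\theta_x\eta)>r^{-2}\}$ therefore form a rare family. Moreover $V_r\le r$, and $V_r\to V$ $\nu$-a.s. By Theorem~\ref{rare} and \eqref{transfer}, there is $C_2$ such that
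\[
G':=\{\eta:V(\theta_x\eta)\le C_2+|x|^{1/2}\text{ for all }x\}
\]
satisfies $P_\nu(\be_s\in G')\ge3/4$ for all large $s$. The clock is silent on $[s-1,s]$ with probability $e^{-1}>1/4$. Hence $P_\nu(\theta_{X_{s-1}}\eta_s\in G')\ge c$ for large $s$.

\medskip\noindent{\it Step 3.} Choose $z\in U$ with $\min_\eta u(z,\eta)>0$ and $z\cdot\ell\ne0$. Put
\[
\psi_t(\eta):=z\cdot\ell+E_{\theta_z\eta}[X_t\cdot\ell]-E_\eta[X_t\cdot\ell].
\]
A jump of the walk by $z$ at time $s$ changes the martingale $E[X_n\cdot\ell|\F_s]$ by $\psi_{n-s}(\be_{s-})$. Thus
\[
\mathrm{Var}(X_n\cdot\ell)\ge c\int_0^nE_\nu\psi_{n-s}(\be_s)^2\,ds.
\]
For $\eta\in G'$, \eqref{bounded} gives $\sum_{j<k}\psi_t(\theta_{jz}\eta)=k\,z\cdot\ell+O(\sqrt k)$, uniformly in $t$. So for a large fixed $k$, one of these terms is at least $1/k$ in absolute value.

Given the environment and $X_{s-1}$, each event $\{X_s=X_{s-1}+jz\}$ with $0\le j<k$ has probability at least $c$. By Step 2 the integrand is therefore bounded below for large $s$. Hence $\mathrm{Var}(X_n\cdot\ell)\ge cn$ for large $n$. This contradicts $\ell\cdot\Sigma\ell=0$ and proves part (i).

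\subsection{Two walks in one environment}
Under $P_{\eta,x}$, let $X$ and $X'$ move in the same environment, started from $\eta$. They have independent clocks and coins, and $X_0=0$, $X'_0=x$. Put $Y'_t:=X'_t-x-vt$ and $\Delta_t:=X'_t-X_t$. We enlarge $\F_t$ to include the second walk.

\begin{lemma}\label{cross}
Let $h$ be large and let $b=h2^{-k}\in[h^{1/30},h]$. There is a function $H(\eta)\prec hb^{-1/10}$ such that, for all $\eta$ and $x$,
\[
\big|E_{\eta,x}[Y_hY_h'^{\top}]\big|\le H(\eta)+H(\theta_x\eta)+Cb^2E_{\eta,x}\#\{0\le j<h/b:|\Delta_{jb}|\le b^2\}.
\]
\end{lemma}
\begin{proof}
Take $H(\eta):=1+b^{-1/10}E_\eta[|Y_h|^2+|M_b|^2]+b^{1/10}E_\eta|Y_h-M_b|^2$. By \eqref{mom1} it has the stated size. The first two terms on the right then cover the cost of replacing $Y_h,Y'_h$ by the martingale sums $M_b,M'_b$.

Now $E_{\eta,x}[M_bM_b'^\top]$ is the expected sum of the conditional covariances of the two increments over the blocks $[jb,(j+1)b]$. Each covariance is at most $Cb^2$. Suppose that $|\Delta_{jb}|>b^2$. By finite speed, up to a negligible error the two increments are then determined by $\F_{jb}$ and by disjoint families of rings and coins. So their conditional covariance is negligible.
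\end{proof}

Set $\alpha:=1/40000$. We say that the walks {\it separate} on $[t,t+h]$ if $|\Delta|\ge h^{1/3}$ throughout this interval and $|\Delta_{t+h}|\ge h^{1/2-\alpha/2}$.

\begin{lemma}\label{stage}
Outside a set of $\eta$ whose $\nu$-measure is negligible in $h$,
\[
\sup_{|x|\ge h^{1/2-\alpha}}P_{\eta,x}(\text{the walks do not separate on }[0,h])\le Ch^{-\alpha}.
\]
\end{lemma}
\begin{proof}
By finite speed we may assume $|x|\le h^3$. Then only polynomially many $x$ are involved. So, outside a negligible set of $\eta$, each of the $\prec$-bounds used below holds in $L^p(P_{\eta,x})$ up to a factor $h^\kappa$, for all these $x$ at once. Here $p$ is a large and $\kappa$ a small fixed number.

Put $m:=\lceil h^{1/100}\rceil$ and $g:=h/m$. Let $J_j:=(\Delta_{jg}-\Delta_{(j-1)g})/\sqrt g$ as long as $|\Delta_{ig}|\ge h^{1/2-2\alpha}$ for all $i<j$. Afterwards let the $J_j$ be independent centered Gaussian vectors with covariance $2\Sigma$.

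By \eqref{mom1}, the oscillation of $\Delta$ in one block is $\prec g^{1/2}$, which is far smaller than $h^{1/2-2\alpha}$. Apply Lemma~\ref{cross} to a block of length $g$ starting at distance at least $h^{1/2-2\alpha}$, with $b$ of order $g^{1/5}$. The last term in that lemma is then negligible. Together with \eqref{mom1} and \eqref{mom2}, this verifies the hypotheses of Lemma~\ref{lindeberg} with $\Gamma=2\Sigma$.

For a path $f$ on $[0,1]$ put $f^x:=x/\sqrt h+f$. Let $F(f)$ be
\[
\min\Big\{h^{2\alpha}\inf_s|f^x_s|-2,\ h^{\alpha/2}|f^x_1|-2\Big\},
\]
truncated to lie in $[0,1]$. Its Lipschitz constant is at most $h^{2\alpha}$. Since $\Sigma$ is non-degenerate and $d\ge3$, a Brownian motion started at distance at least $h^{-\alpha}$ hits the ball of radius $3h^{-2\alpha}$ with probability at most $Ch^{-\alpha}$. The probability that it ends in the ball of radius $3h^{-\alpha/2}$ obeys the same bound. Therefore
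\[
EF(I)\ge1-Ch^{-\alpha}-Ch^{2\alpha}m^{-1/100}\ge1-Ch^{-\alpha}.
\]
On $\{F(I)>0\}$ no Gaussian vector was used, and the walks separate unless the oscillation bound fails.
\end{proof}

\begin{lemma}\label{occupation}
For two walks started at $0$ with $\eta_0\sim\nu$, and for $b\in[n^{1/20},2n^{1/20}]$,
\[
b^2E\#\{0\le j\le n/b:|\Delta_{jb}|\le b^2\}\le Cn^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $h_{j+1}:=\lfloor h_j^{1+\alpha}\rfloor$, where $h_0$ is an integer so large that $h_{j+1}\ge2h_j$ for all $j$. Note that $h_{j+1}^{1/2-\alpha}\le h_j^{1/2-\alpha/2}$. For $i\le j$ put $t_{ij}:=h_i+\dots+h_{j-1}\le h_j$, and define
\[
g_j(\eta):=\max_{i\le j}\sup_xP_{\eta,x}\big(|\Delta_{t_{ij}}|\ge h_j^{1/2-\alpha},\text{ no separation on }[t_{ij},t_{ij}+h_j]\big).
\]
By Lemma~\ref{stage}, the Markov property and \eqref{transfer}, $\nu(g_j>Ch_j^{-\alpha})$ is negligible. The points $|x|>h_j^3$ contribute negligibly, so altering $\eta$ outside $\Lambda_{h_j^4}$ changes $g_j$ negligibly.

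By Remark~\ref{localize} and Theorem~\ref{rare}, we can fix a large $i$ and a set $G''$ with two properties. First, $\sum_{j\ge i}g_j\le1/2$ on $G''$. Second, $P_\eta(\be_t\in G'')\ge1/2$ outside a set of $\eta$ that is negligible in $t$.

Call a time $s$ {\it favourable} if $\be_s\in G''$ and $|\Delta_s|\ge h_i^{1/2}$. Given the environment, the first walk and $X'_{s-1}$, the second condition has probability at least $c$, by ellipticity. Put $K:=\lceil n^{1/100}\rceil$. By \eqref{transfer}, w.o.p.\ each positive multiple of $K$ in $[0,n]$ is favourable with conditional probability at least $c/2$, given the history up to the previous one. So w.o.p.\ every subinterval of $[0,n]$ of length $K^2$ contains a favourable integer time.

At the first favourable integer time we start a {\it trial}. It requires separation on consecutive intervals of lengths $h_i,h_{i+1},\dots$. The trial ends as soon as a requirement is violated, and we then wait for the next favourable integer time. Each trial lasts forever with conditional probability at least $1/2$, so w.o.p.\ there are at most $K$ trials.

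During a trial, $|\Delta|\le b^2$ is possible only in the intervals with $h_j\le b^6$. The number of indices in the statement is thus w.o.p.\ at most $CK(K^2+b^6)\le Cn^{0.31}$. As $b^2\le4n^{0.1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quenched}(ii)]
Start both walks at $0$ with $\eta_0\sim\nu$. As before, take $m=\lceil n^{1/400}\rceil$ blocks of length $g=n/m$, and choose $b=g2^{-k}\in[n^{1/20},2n^{1/20}]$. By Lemmas~\ref{cross} and~\ref{occupation}, in each block the conditional cross-moment of the two normalized increments has $L^1$ norm at most
\[
C_\kappa n^{\kappa-1/200}+Cn^{1/2}/g=o(1/m)
\]
for small $\kappa$. So Lemma~\ref{lindeberg} applies to the pair of walks with $\Gamma=\Sigma\oplus\Sigma$.

Let $F$ be bounded and Lipschitz for the Skorokhod metric on $D([0,1];\R^d)$, and hence for the uniform norm. We obtain
\[
\big|E[F(X^{(n)})F(X'^{(n)})]-(EF(\mathbf B))^2\big|\le C_Fn^{-c}.
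\]
The walks are independent given the environment, each with law $P^\omega$. Together with \eqref{one-walk}, this gives
\[
E_\nu\big[\big(E^\omega F(X^{(n)})-EF(\mathbf B)\big)^2\big]\le C_Fn^{-c}.
\]
The right side is summable along $n_k:=k^{2/c}$. Using a countable convergence-determining family of such $F$, we conclude that for almost every $\omega$ the processes $X^{(n_k)}$ converge in $P^\omega$-law to $\mathbf B$ on $[0,1]$.

For real $n\in[n_{k-1},n_k]$ we have $X^{(n)}_t=(n_k/n)^{1/2}X^{(n_k)}_{tn/n_k}$, and $n_k/n\to1$. Since the limit is continuous, the whole family $X^{(n)}$ converges on $[0,1]$. By scaling it converges on every bounded interval.
\end{proof}

\end{document}
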